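\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\Lie}{\mathcal L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\DeclareMathOperator{\tr}{tr}
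\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Quasinormal modes of relativistic stars]{Quasinormal modes of relativistic stars: the quadrupole formula and the Chandrasekhar--Friedman--Schutz instability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study linear oscillations of rigidly rotating barotropic stars in general relativity. For weakly relativistic polytropes, quasinormal modes are constructed by complex scaling. A low energy analysis shows that their imaginary parts are given to leading order by Einstein's quadrupole formula and its higher multipole analogues. At high energy, we prove that every rotating star with no ergoregion and no trapped corotating light rays has infinitely many exponentially growing modes, however slowly it rotates.
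\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Oscillating stars and gravitational radiation}

A star that oscillates non-radially emits gravitational waves. Its Newtonian normal modes should therefore turn into quasinormal modes (QNMs) with complex frequencies, see the review \cite{KS}. There are two classical predictions for the imaginary parts.

The first concerns their size. By formal asymptotic expansions, Thorne \cite{Th} found that the damping of a weakly relativistic star agrees with the quadrupole formula, see also \cite{Bu}. Linearization around Minkowski space does not justify this, since in a self-gravitating body the gravitational stresses radiate as strongly as the material ones. The lack of a derivation with controlled errors was stressed by Ehlers, Rosenblum, Goldberg and Havas \cite{ERGH}. The formal theory is now highly developed \cite{Bl}. The rigorous results known to us either stop before the order at which radiation reaction enters \cite{Ol} or treat model field theories \cite{BKRR}.

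The second concerns their sign. Chandrasekhar \cite{Ch} discovered that radiation can amplify a mode of a rotating star, and Friedman and Schutz \cite{FS} argued that this makes \emph{every} rotating perfect fluid star unstable. In general relativity, Friedman \cite{Fr} constructed perturbations of negative canonical energy for all large azimuthal numbers. This shows that the star is unstable or marginally unstable, but it yields neither a mode nor exponential growth. The onset of instability has been located numerically \cite{SF}. Exponential growth can be deduced from negative energy for axisymmetric perturbations \cite{PSW}, where the present mechanism is absent. For the related ergoregion instability of scalar waves, unboundedness was proved by Moschidis \cite{Mo}. To our knowledge, no growing mode driven by gravitational radiation has been rigorously constructed for any star.

We prove both predictions for the linearized Einstein--Euler equations, in the following setting. We use the signature $(-,+,+,+)$ and units with $G=c=1$. The fluid is described by the one-form $w=Hu^\flat$, where $u$ is its velocity and $H$ its enthalpy per unit rest mass. The pressure is $p(H)=(H-1)_+^{\nu+1}p_0(H)$, with $\nu>1$ and $p_0$ smooth and positive. We write $n=p'(H)$, $n'=p''(H)$ and $N=n/H$, and assume $n'>0$ for $H>1$. The equations are
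\begin{equation}\label{EE}
\mathrm{Ein}(g)=8\pi T,\quad T=Nw\otimes w+pg,\qquad \dv(Nw)=0,\qquad N\iota_{w^\sharp}dw=0.
\end{equation}
On $\R_{x^0}\times\R^3_x$, let $r=|x|$ and $\zeta=x^1+ix^2=se^{i\varphi}$. The notation $O_\infty(r^{-a})$ means that each derivative gains a factor $r^{-1}$.

\begin{defn}\label{def_star}
A \emph{star} of angular velocity $\Omega$ is a solution of \eqref{EE} with the following properties.
\begin{enumerate}
\item The metric is $C^3$. It is invariant under $\partial_0$, $\partial_\varphi$ and $(x^0,\varphi)\mapsto(-x^0,-\varphi)$. Both $\partial_0$ and $dx^0$ are timelike.
\item The fluid fills $\R\times\cS$, where $\bar\cS$ is an embedded closed ball. Near $\bar\cS$, the field $k=\partial_0+\Omega\partial_\varphi$ is timelike, $u=k/|k|$, and $H=\mu/|k|$ for a constant $\mu$. We have $H>1$ in $\cS$, while $H=1$ and $dH\ne0$ on $\partial\cS$.
\item Outside $\bar\cS$ the metric is smooth and Ricci flat, with
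\[
g=-(1-2M/r)(dx^0)^2+(1+2M/r)\,dx^2+O_\infty(r^{-3/2}).
\]
\end{enumerate}
\end{defn}

A field has frequency $\sigma$ and azimuthal number $m$ if $\Lie_{\partial_0}=-i\sigma$ and $\Lie_{\partial_\varphi}=im$ on it. Its corotating frequency is $\omega=\sigma-m\Omega$. A \emph{mode solution} is such a pair $(\delta w,\delta g)=(a,h)$, with $h\in H^2_{\rm loc}$ and $\sqrt n\,a,\sqrt{n'}\,\delta H\in L^2(\cS)$, which solves the linearization of \eqref{EE}. The Einstein and continuity equations are required to hold in distributions across $\partial\cS$, which encodes the free boundary condition. A \emph{growing mode} is a mode solution with $\Im\sigma>0$ and $h\in H^2(\R^3)$ which is not pure gauge, that is, not of the form $\Lie_\xi(w,g)$.

\subsection{Quasinormal modes of weakly relativistic stars}

A Newtonian polytrope of angular velocity $\Omega_0$ is given by
\begin{equation}\label{newt}
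\fh_0=\mu_0-V+\tfrac12\Omega_0^2s^2,\qquad \rho=1_{B_R}(\fh_0)_+^\nu,\qquad \Delta V=4\pi\rho,\qquad V(\infty)=0,
\end{equation}
where $\Delta=\sum\partial_i^2$ and $V$ is axisymmetric and even in $x^3$. Put $\rho'=1_{B_R}\nu(\fh_0)_+^{\nu-1}$. We call the polytrope \emph{regular} if two conditions hold:
\begin{itemize}
\item $\bar\cS_0=\{\fh_0\ge0\}\cap\bar B_R$ is an embedded ball in $B_R$ with $d\fh_0\neq0$ wherever $\fh_0=0$;
\item $\Delta+4\pi\rho'$ has no axisymmetric, even null solution vanishing at infinity.
\end{itemize}
The Lane--Emden stars with $1<\nu<5$ and their slowly rotating perturbations are regular. A regular polytrope is the limit of stars $g_\eps$ with $\Omega=\eps\Omega_0$, where $\eps$ plays the role of $1/c$. This goes back to Heilig \cite{He} and is reproved in Proposition \ref{prop_background} in the form we need.

For large $m$, a regular polytrope has two fundamental modes, or \emph{f-modes}. Their corotating frequencies $\varpi_0$ have opposite signs and $|\varpi_0|\asymp\sqrt m$. For slowly rotating Lane--Emden stars this holds for all $m\ge2$, see Lemma \ref{lemma_fmode}.

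\begin{thm}\label{thm_qnm}
Let $\lambda_0=\varpi_0+m\Omega_0\neq0$ be the frequency of an f-mode of a regular polytrope, $m\geq 2$. There is a disc around $\lambda_0$ such that the following holds for small $\eps$. The linearized equations on $g_\eps$, reduced to $B_R$ by means of the cutoff resolvent of the gravitational field, continue holomorphically in $\lambda=\sigma/\eps$ from the upper half-plane to this disc. They have exactly one QNM $\eps\lambda_\eps$ of azimuthal number $m$ there. It is simple, and $\lambda_\eps\to\lambda_0$.

The resonant state is a mode solution in a region $r<\delta/\eps$ and is not pure gauge. If $\Im\lambda_\eps>0$, it extends to a growing mode.
\end{thm}

The method is the one used by Stucker \cite{St24} for the Kerr black hole; see \cite{St26,TT} for further applications to black holes. Complex scaling is applied only far from the source, and is combined with a separate Fredholm theory in the interior. Estimates uniform in the limit $\sigma\to0$ come from two model operators, one at zero energy and one on the scale $r\sim1/|\sigma|$, compare \cite{GH}. The Newtonian limit is a low energy limit of exactly this kind. The first model is Newtonian gravity and the second is linearized gravity on Minkowski space.

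\subsection{Quasinormal modes in the high and low energy limits}

Our high energy result requires no weak field assumption. We call a null geodesic \emph{corotating} if it is orthogonal to $k$.

\begin{thm}\label{thm_high}
Consider a star with $\Omega>0$ in which every corotating null geodesic escapes to $r=\infty$ in both directions. There are $z,c>0$ such that for every sufficiently large $m$ the star has a growing mode of azimuthal number $m$, with
\[
\Re\sigma_m=m\Omega-(z+o(1))\sqrt m,\qquad 0<\Im\sigma_m\le e^{-cm}.
\]
\end{thm}

\begin{rmk}
The case $\Omega<0$ follows by reflection. Corotating null geodesics never enter the region where $k$ is timelike. For slow rotation they are therefore far from the star, and the hypothesis does not exclude photon spheres. It holds for the stars $g_\eps$ when $\eps\le\eps_0$. For the Lane--Emden family, $\eps_0$ is independent of small $\Omega_0$, so that \emph{all} rotating members of this two-parameter family are unstable.
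\end{rmk}

To prove Theorem \ref{thm_high}, we compare with a Dirichlet problem, as in the theory of shape resonances \cite{HS}. The difficulty is to find the sign of an exponentially small imaginary part, and to show that it is not zero. We add an artificial, gauge invariant absorption of gravitational energy, which moves the mode into the upper half-plane. When the absorption is removed, the mode could only reach the real axis by becoming pure gauge outside the star. We show that this is impossible for surface waves.

At low energy we obtain the precise rate. For a Newtonian mode $(\delta\rho,\delta v,\delta\fh,\delta V)$, define its multipole moment and its corotating energy by
\[
I=\int\delta\rho\,\bar\zeta^{\,m}\,dx,\qquad E=\frac12\int\Bigl(\rho|\delta v|^2+\delta\rho\,\overline{(\delta\fh+\delta V)}\Bigr)dx .
\]

\begin{thm}\label{thm_low}
In the setting of Theorem \ref{thm_qnm} we have $I\ne0$, $E>0$ and, as $\eps\to0$,
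\begin{equation}\label{formula}
\Im\lambda_\eps=-\eps^{2m+1}\,\frac{(m+1)(m+2)}{m(m-1)(2m+1)!}\,\frac{\varpi_0\lambda_0^{2m+1}|I|^2}{2E}\,\bigl(1+o(1)\bigr).
\end{equation}
\end{thm}

\begin{rmk}
Let $m=2$ and $\Omega_0=0$, and let $I_{ij}$ be the trace-free quadrupole tensor of $\delta\rho$. Then $\sum|I_{ij}|^2=|I|^2/4$, and \eqref{formula} says that energy is lost at the rate
\[
-2E\,\Im\lambda_\eps\sim\tfrac15\,\eps^5\lambda_0^6\sum|I_{ij}|^2 .
\]
This is the quadrupole formula. In general, \eqref{formula} is the rate predicted in \cite{Th,IL91}. The mode grows exactly when $\varpi_0\lambda_0<0$, which is the Friedman--Schutz criterion.
\end{rmk}

\begin{rmk}
Our results are linear. We do not treat binaries, differential rotation, non-barotropic matter or stars with ergoregions.
\end{rmk}

\subsection{Outline of the paper}
\begin{itemize}
\item Section \ref{sec_prelim} reduces the linearized equations to a Hermitian system.
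\item Section \ref{sec_qnm} introduces complex scaling and proves Theorem \ref{thm_qnm}.
\item Section \ref{sec_high} proves Theorem \ref{thm_high}. The main steps are Lemmas \ref{lemma_rad} and \ref{lemma_ext}.
\item Section \ref{sec_low} proves Theorem \ref{thm_low}. The main step is Proposition \ref{prop_wave}.
\end{itemize}

\section{Preliminaries}\label{sec_prelim}

We identify a field of frequency $\sigma$ with its restriction to $x^0=0$. The bracket $\br{\cdot,\cdot}$ denotes contraction with $g$ and is antilinear in the second slot. In sesquilinear forms, the second argument is given the frequency $\bar\sigma$. The integrand is then stationary and holomorphic in $\sigma$. Integrals are taken with respect to $\sqrt{-g}\,dx$ unless another measure is shown.

\subsection{The reduced equations}

We describe the fluid perturbation by a single potential, following Ipser and Lindblom \cite{IL91,IL92}. Let $\mathcal J\sqrt{-g}$ and $\cT\sqrt{-g}$ be the variations of the densities $Nw^\alpha\sqrt{-g}$ and $T^{\alpha\beta}\sqrt{-g}$ in the direction $(a,h)$. The first variation of $p\sqrt{-g}$ is $(-Nw^\alpha a_\alpha+\frac12T^{\alpha\beta}h_{\alpha\beta})\sqrt{-g}$. Differentiating again gives
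\begin{equation}\label{hess}
\begin{split}
-\br{\mathcal J,a'}+\tfrac12\br{\cT,h'}={}&(n'-N)\,\delta H\,\overline{\delta H'}-N\br{a-hw,a'-h'w}\\
&+\tfrac n2\bigl(\delta H\,\overline{\tr h'}+\tr h\,\overline{\delta H'}\bigr)+p\bigl(\tfrac14\tr h\,\overline{\tr h'}-\tfrac12\br{h,h'}\bigr),
\end{split}
\end{equation}
where $2H\,\delta H=h(w^\sharp,w^\sharp)-2a(w^\sharp)$. In particular $\mathcal J=N(a-hw)^\sharp$ modulo $w^\sharp$.

Write $w^\sharp=\kappa k$. The linearized Euler equation is $\iota_{\mathcal J}dw+\kappa N\iota_kda=0$. For $\omega\neq0$ put $\psi=ia(k)/\omega$. Cartan's formula gives $\iota_kda=-i\omega(a-d\psi)$. Hence the Euler equation is equivalent to
\begin{equation}\label{euler}
a-hw=(1-C/\omega)^{-1}(d\psi-hw),\qquad C\alpha=(i\kappa)^{-1}\iota_{\alpha^\sharp}dw,
\end{equation}
provided that the inverse exists. The endomorphism $C$ is Hermitian and annihilates $w$, so its eigenvalues are real. We always assume that $|\omega|$ exceeds their supremum over $\cS$. Conversely, for any $\psi$, formula \eqref{euler} defines a solution $a$ of the Euler equation with $a(k)=d\psi(k)$. Thus
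\begin{equation}\label{dH}
\delta H=i\omega\psi/|k|+h(w^\sharp,w^\sharp)/(2H).
\end{equation}

Let $\fb_\sigma(\psi,h;\psi',h')$ be the integral of \eqref{hess}, with $a$ given by \eqref{euler} and $a'=d\psi'$. It is Hermitian for real $\sigma$.

Let $d$ be the distance to $\partial\cS$, so that $N\asymp d^\nu$ and $n'\asymp d^{\nu-1}$. Let $\cH$ be the completion of the smooth functions on $\bar\cS$ of azimuthal number $m\geq2$ in the norm $\|\psi\|_\cH^2=\int d^\nu|\nabla\psi|^2$. We have
\begin{equation}\label{hardy}
m^2\!\int d^\nu|\psi|^2+m\!\int d^{\nu-1}|\psi|^2\lesssim\|\psi\|_\cH^2,\qquad
\int d^{\nu-1}|\psi|^2\lesssim\eta\|\psi\|_\cH^2+\int_{d>\eta}|\psi|^2
\end{equation}
for small $\eta>0$. The first bound follows from $m|\psi|\le s|\nabla\psi|$ and an integration by parts in $d$. The second is Hardy's inequality applied to a cutoff of $\psi$ to $d<2\eta$. It shows that $\cH$ embeds compactly into $L^2(d^{\nu-1})$. Note that $\cT\in L^2$ if $\psi\in\cH$ and $h\in L^2_{\rm loc}$.

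Put $\check h=h-\frac12(\tr h)g$ and $\Upsilon=\dv\check h$. The variation of $\mathrm{Ein}^{\alpha\beta}\sqrt{-g}$, divided by $\sqrt{-g}$, is
\begin{equation}\label{ein}
-\tfrac12(Ph)^{\alpha\beta}+\nabla^{(\alpha}\Upsilon^{\beta)}-\tfrac12g^{\alpha\beta}\dv\Upsilon,\qquad Ph=\Box\check h+\mathcal Rh .
\end{equation}
Here $\mathcal R$ has order zero and is linear in the curvature. It is symmetric, because \eqref{ein} is a multiple of the Hessian of the Hilbert action. We write $P(\sigma)$ for $P$ acting at frequency $\sigma$. It is elliptic since $\partial_0$ is timelike. We will study the system
\begin{equation}\label{sys}
\fb_\sigma(\psi,h;\psi',0)=0\quad\forall\psi'\in\cH,\qquad P(\sigma)h=-16\pi\cT(\psi,h)+f .
\end{equation}

\begin{lemma}\label{lemma_gauge}
If \eqref{sys} holds with $f\in L^2$ and $\dv f=0$, then $(\Box+\Ric)\Upsilon=0$. If $f=0$ and $\Upsilon=0$, then $(a,h)$ is a mode solution.
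\end{lemma}
\begin{proof}
The first equation of \eqref{sys} says that $\dv\mathcal J=0$ on the whole spacetime. We linearize the identity $\dv T=\dv(Nw)w+N\iota_{w^\sharp}dw$. By \eqref{euler}, the variation of $\dv T$ equals $(\dv\mathcal J)w$. This holds first for smooth $\psi,h$, since $n'\in W^{1,1}$, and then by density. The linearized Bianchi identity now shows that the $\Upsilon$ terms in \eqref{ein} are divergence free. This is the first claim. The second follows from \eqref{ein}.
\end{proof}

Testing \eqref{sys} with $(\psi,h)$ on a ball $B_r$ containing the sources gives the \emph{flux identity}
\begin{equation}\label{flux}
Q_\sigma(\psi,h)+F_r=\frac1{32\pi}\int\br{f,h},
\end{equation}
where
\begin{align*}
Q_\sigma(\psi,h)&=\fb_\sigma(\psi,h;\psi,h)-\frac1{32\pi}\int_{B_r}\bigl(\br{\nabla\check h,\nabla h}-\br{\mathcal Rh,h}\bigr),\\
F_r&=\frac1{32\pi}\int_{\partial B_r}\br{\nabla^r\check h,h}\sqrt{-g}\,dS .
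\end{align*}
For fixed profiles $\psi,h$, the function $Q_\sigma$ is holomorphic in $\sigma$ and real for real $\sigma$.

Suppose that a mode solution equals $\Lie_\xi(w,g)$. After projection, $\xi$ has azimuthal number $m$. It then has frequency $\sigma$, because a Killing field is determined by its $1$-jet on the axis and so has azimuthal numbers at most $1$. Cartan's formula gives
\begin{equation}\label{puregauge}
\psi=w(\xi).
\end{equation}

\subsection{Two standard results}

A \emph{zero} of an operator family is a point where it is not invertible. We use the Gohberg--Sigal theorem \cite[Appendix C.4]{DZ} in the following form.

\begin{prop}\label{GS}
Let $A_t(\sigma)$, $t\in[0,1]$, be Fredholm operators, holomorphic in a disc or half-disc and jointly norm continuous up to its boundary. If they are invertible on the boundary, then the number of zeros, with multiplicity, is independent of $t$.
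\end{prop}

Write $L^{2,\gamma}=\br r^{-\gamma}L^2$. The next result is Rellich's uniqueness theorem.

\begin{prop}\label{rellich}
Let $\sigma\ne0$, $c$ and $a^{ij}=\delta^{ij}+O_\infty(r^{-3/2})$ be real. Suppose that near infinity a vector-valued function $U\in L^{2,-1/2}$ satisfies
\[
|(a^{ij}\partial_i\partial_j+\sigma^2+c/r)U|\lesssim r^{-3/2}(|U|+|\nabla U|).
\]
Then $U=0$ near infinity.
\end{prop}

The weighted estimates of \cite[Section 30.2]{Ho}, applied repeatedly to each component, give rapid decay. The conclusion is then \cite[Theorem 17.2.8]{Ho}, with the Carleman estimate summed over the components.

\section{Quasinormal modes from the complex scaled system}\label{sec_qnm}

In this section we describe the Newtonian modes, construct the stars $g_\eps$ together with their complex deformations, and prove Theorem \ref{thm_qnm}.

\subsection{Newtonian modes}

A Newtonian mode of corotating frequency $\varpi$, with $|\varpi|>2|\Omega_0|$, is determined by a potential $\psi\in\cH$ through
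\begin{gather*}
\delta v=M_\varpi\nabla\psi,\qquad \delta\fh+\delta V=i\varpi\psi,\qquad\delta\rho=\rho'\delta\fh,\qquad\Delta\delta V=4\pi\delta\rho,\\
M_\varpi=(1-C_0/\varpi)^{-1},\qquad C_0=-2i\Omega_0\,e_3\times{}.
\end{gather*}
Suppose that $-\Delta-4\pi\rho'$ is positive definite at azimuthal number $m$. Then $\delta\rho=i\varpi\cG\psi$, where
\[
\cG=\sum_{j\ge0}\rho'\bigl(4\pi(-\Delta)^{-1}\rho'\bigr)^j .
\]
The continuity equation says that $\psi$ lies in the kernel of the Fredholm form
\[
q_\varpi(\psi)=\varpi^2(\cG\psi,\psi)-\int\rho\,M_\varpi\nabla\psi\cdot\nabla\bar\psi\,dx .
\]
Let $\varpi_*^2=\inf\int\rho|\nabla\psi|^2dx/(\cG\psi,\psi)$. We call $m\ge2$ \emph{admissible} if the above positivity holds and $\varpi_*^2>8\Omega_0^2$.

\begin{lemma}\label{lemma_fmode}
For a regular polytrope, all large $m$ are admissible and $\varpi_*^2\asymp m$. For $1<\nu<5$ and small $\Omega_0$, the Lane--Emden star deforms to a regular polytrope for which all $m\ge2$ are admissible.

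If $m$ is admissible, each half-line $\pm\varpi>2|\Omega_0|$ contains a first zero $\varpi_0$ of $q_\varpi$, called an f-mode. It is simple, $||\varpi_0|-\varpi_*|\le2|\Omega_0|$, and its null vector satisfies $I\neq0$, $E>0$ and $\partial_\varpi q_{\varpi_0}(\psi)=2E/\varpi_0$.
\end{lemma}
\begin{proof}
For large $m$, the operator $(-\Delta)^{-1}$ is $O(m^{-2})$ on $B_R$, so $\rho'\le\cG\le2\rho'$. Then \eqref{hardy} gives $\varpi_*^2\gtrsim m$. A cutoff of $e^{-md+im\varphi}$ away from the axis gives the upper bound.

For the Lane--Emden star, the regular radial null solution of $\Delta+4\pi\rho'$ is $\frac2{\nu-1}\fh_0+r\fh_0'$. It tends to $2\mu_0/(\nu-1)\ne0$ at infinity. On spherical harmonics of degree $1$ there is the positive null solution $-\fh_0'$. Hence $-\Delta-4\pi\rho'\ge4r^{-2}$ in degrees at least $2$. The assertions for small $\Omega_0$ follow from the implicit function theorem and \eqref{hardy}.

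Let $\Lambda(\varpi)$ be the supremum of the ratio of the two terms of $q_\varpi$. It is attained, by compactness. The eigenvalues of $\varpi^{-2}M_\varpi$ are $\varpi^{-2}$ and $(\varpi(\varpi\pm2\Omega_0))^{-1}$. So $\Lambda$ increases strictly with $|\varpi|$ on each half-line, and
\[
|\varpi|(|\varpi|-2|\Omega_0|)\le\varpi_*^2\Lambda(\varpi)\le|\varpi|(|\varpi|+2|\Omega_0|).
\]
This locates the unique point $\varpi_0$ with $\Lambda=1$.

For $\psi=fe^{im\varphi}$, both terms of $q_\varpi$ are real forms in $f$. For real $f$, the second is unchanged when $f$ is replaced by $|f|$. The first increases strictly unless $f$ has one sign, since $(-\Delta+m^2/s^2)^{-1}$ has a positive kernel. Thus the kernel of $q_{\varpi_0}$ is spanned by a function with $f\ge0$, and $I\neq0$. Finally, $\varpi\partial_\varpi M_\varpi=M_\varpi-M_\varpi^2$ gives
\[
\varpi_0\,\partial_\varpi q_{\varpi_0}(\psi)=\varpi_0^2(\cG\psi,\psi)+\int\rho|\delta v|^2dx=2E>0.\qedhere
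\]
\end{proof}

\subsection{The complex scaled metric}

Take $\mu=1+\eps^2\mu_0$, $\Omega=\eps\Omega_0$ and
\[
p=\eps^4\fh_+^{\nu+1}/(\nu+1),\qquad \fh=(H-1)/\eps^2 .
\]
A constant rescaling of the metric makes this equation of state independent of $\eps$.

Fix a smooth function $\chi$ with $\chi=0$ on $(-\infty,0]$, $\chi=1$ on $[5,\infty)$ and $0\le\chi'\le\frac14$. For $L\ge2R$ and small real $\theta$, set
\[
\phi_\theta(x)=e^{\theta\chi(\log(r/L))}x .
\]
We pull back Cartesian components as scalars. Then $\partial_i$ becomes a vector field $\partial_i^\theta$ which extends holomorphically in $\theta$. This is Hunziker's form of complex scaling \cite{Hu}. Let $C^{j,\alpha}_b$ be the scale invariant H\"older space of functions decaying like $r^{-b}$, where $0<\alpha<\min(1,\nu-1)$.

\begin{prop}\label{prop_background}
Let a regular polytrope be given. For small $\eps$ there is a star $g_\eps=g_{\rm Mink}+\eps^2\gamma$ with $\gamma_{\alpha\beta}\to-2V\delta_{\alpha\beta}$ in $C^{2,\alpha}_{3/4}$. All its null geodesics escape to infinity. There is $\beta>0$ such that $\gamma\circ\phi_\theta$ extends holomorphically to $|\theta|<2\beta$ and is bounded in $C^{2,\alpha}_{3/4}$, uniformly in $\eps$ and $L$.
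\end{prop}
\begin{proof}
We work with stationary tensors that have the symmetries of Definition \ref{def_star} and are even under $x^3\mapsto-x^3$. Define the fluid in $B_R$ by $u=k/|k|$ and $H=\mu/|k|$. For such metrics the fluid equations hold automatically. The harmonically reduced Einstein equation reads
\begin{equation}\label{reduced}
\Delta\gamma=S_\eps(\gamma)+\eps^2\mathcal Q_\eps(\gamma).
\end{equation}
Here $\mathcal Q_\eps$ consists of terms $\gamma\,\partial^2\gamma$ and $\partial\gamma\,\partial\gamma$ with coefficients analytic in $\eps^2\gamma$. The source $S_\eps$ is supported in $B_R$, continuous in $\eps$ and $C^1$ in $\gamma$, with
\[
S_0(\gamma)_{\alpha\beta}=-8\pi\bigl(\mu_0+\tfrac12\gamma_{00}+\tfrac12\Omega_0^2s^2\bigr)_+^\nu\delta_{\alpha\beta}.
\]
The Laplacian is an isomorphism $C^{2,\alpha}_{3/4}\to C^{0,\alpha}_{11/4}$. The linearization at $\eps=0$ is $\dot\gamma\mapsto\Delta\dot\gamma+4\pi\rho'\dot\gamma_{00}\delta$, which is invertible by regularity. The implicit function theorem gives $\gamma$, locally uniformly in $\Omega_0$. By elliptic regularity, $\gamma$ is $C^{3,\alpha}$, smooth in vacuum, and $O_\infty(r^{-3/4})$.

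By the Bianchi identity, the harmonic gauge one-form is annihilated by $\Box+\Ric$. By Hardy's inequality this is a small perturbation of $\Delta$ on $\dot H^1$, so the one-form vanishes. The right side of \eqref{reduced} is $O_\infty(r^{-7/2})$. Hence the trace reversal of $\gamma$ is $c^{\alpha\beta}/r+O_\infty(r^{-3/2})$, and the gauge condition forces $c^{i\beta}=0$. This gives the required asymptotics. Along null geodesics, $(r^2)\ddot{\ }=(2+O(\eps^2))|\dot x|^2$, so they escape.

Finally, freeze the source $S=S_\eps(\gamma)$ and replace $\partial$ by $\partial^\theta$ in \eqref{reduced}. This changes $\Delta$ by $O(|\theta|)$ in operator norm, uniformly in $L$. By the contraction principle there is a unique solution in a large ball, and it is holomorphic in $\theta$. For real $\theta$ it equals $\gamma\circ\phi_\theta$.
\end{proof}

\subsection{Invertibility of the complex scaled operator}

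Let $P_\theta(\sigma)$ be the continuation in $\theta$ of the pullback of $P(\sigma)$. It agrees with $P(\sigma)$ in $B_L$. Differential identities, such as those behind Lemma \ref{lemma_gauge}, persist by analytic continuation. We assume $\lambda_0>0$ and take $\theta=i\beta$. For $\lambda_0<0$ one takes $\theta=-i\beta$ and reflects the sector below in the imaginary axis.

Let $J_\theta$ be the Jacobian of $\phi_\theta$. The bilinear form of $-J_\theta(\Delta^\theta+\sigma^2)$ is
\[
t(u,v)=\int\bigl(A_\theta\nabla u\cdot\nabla v-\sigma^2J_\theta uv\bigr)\,dx .
\]
The matrix $A_\theta$ is diagonal in a polar frame, with entries $e^{\theta\chi}(1+\theta\chi')^{\pm1}$. Write $Du=(\nabla u,u/\br r,\sigma u)$. By Proposition \ref{prop_background}, the form of $-J_\theta P_\theta(\sigma)$, acting on the components $u=(\check h^{\alpha\beta})$, is $t-\mathfrak e$, where
\begin{equation}\label{err}
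|\mathfrak e(u,v)|\lesssim\eps^2\int\br r^{-3/4}|Du||Dv|\,dx .
\end{equation}

\begin{lemma}\label{lemma_inv}
There is $\delta_0>0$ such that for small $\eps$, $0<|\sigma|L\le\delta_0$ and $\arg\sigma\in[-\beta/2,\pi/2]$, the forms $t$ and $t-\mathfrak e$ are invertible on $H^1$, uniformly in the norm $\|Du\|$. The same holds for the complex scaled operator $\Box+\Ric$. Moreover, $R(\sigma)=1_{B_R}P_\theta(\sigma)^{-1}1_{B_R}$ is the continuation of $1_{B_R}P(\sigma)^{-1}1_{B_R}$ from $\Im\sigma>0$.
\end{lemma}
\begin{proof}
The entries of $A_\theta$ have arguments in $[-\beta/4,5\beta/4]$. For $r\ge e^5L$, the number $-\sigma^2J_\theta$ has a constant argument in $[-\pi+2\beta,3\beta]$. For each $\sigma$, all these lie in a sector of opening at most $\pi-3\beta/4$. The remaining term is bounded by $|\sigma|^2\|u\|^2_{L^2(r<e^5L)}\lesssim\delta_0^2\|\nabla u\|^2$. Thus a unimodular multiple of $t$ is coercive. By \eqref{err}, the Lax--Milgram theorem applies.

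For $\arg\sigma$ near $\pi/2$, coercivity holds for all $|\theta|<2\beta$, after decreasing $\beta$ if necessary. The cutoff inverse is then holomorphic in $\theta$ and constant for real $\theta$, hence constant. For $\Im\sigma>0$, the operator $P(\sigma):H^2\to L^2$ is Fredholm, so its inverse is meromorphic. The last assertion follows by continuation in $\sigma$.
\end{proof}

\subsection{Definition of quasinormal modes}

\begin{defn}
A QNM is a zero of the holomorphic family
\[
\cA(\sigma)(\psi,h)=\bigl(\fb_\sigma(\psi,h;\cdot,0),\ h+16\pi R(\sigma)\cT(\psi,h)\bigr),\qquad(\psi,h)\in\cH\oplus L^2(B_R).
\]
\end{defn}

By Lemma \ref{lemma_inv}, this does not depend on the choice of complex scaling.

\begin{proof}[Proof of Theorem \ref{thm_qnm}]
Put $\sigma=\eps\lambda$, $\omega=\eps\varpi$ and $L=\delta/\eps$ with $\delta=\delta_0/(2|\lambda_0|)$. Replace $(\psi,h,\cT)$ by $(\eps\psi,\eps^2h,\eps^2\cT)$. Since $\fh\to\fh_0$ in $C^2$, there are axisymmetric diffeomorphisms, tending to the identity in $C^1$, which pull $\fh$ back to $\fh_0$ near $\partial\cS_0$. We use them to identify the spaces $\cH$.

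We have $n=\eps^2\fh^\nu$, $n'=\nu\fh^{\nu-1}$, $w^i=O(\eps)$ and $C=\eps C_0+O(\eps^2)$. Hence \eqref{hess}--\eqref{dH} give
\begin{equation}\label{limb}
\eps^{-4}\fb_\sigma\longrightarrow\int\bigl(\rho'\,\delta\fh\,\overline{\delta\fh'}-\rho\,M_\varpi\nabla\psi\cdot\nabla\bar\psi'\bigr)dx,\qquad\delta\fh=i\varpi\psi+\tfrac12h_{00},
\end{equation}
and
\begin{equation}\label{sizes}
\cT^{00}=\rho'\delta\fh+o(1),\qquad\cT^{0i}=O(\eps),\qquad\cT^{ij}=O(\eps^2)\qquad\text{in }L^2 .
\end{equation}
These statements hold in operator norm. For the terms coupling $\psi$ and $h$, this uses the compact embedding of $\cH$.

Next, $R(\eps\lambda)$ converges in norm to the cutoff of $\Delta^{-1}$ followed by trace reversal. Indeed, if $f_\eps\rightharpoonup f$ in $L^2(B_R)$, then $h_\eps=P_\theta^{-1}f_\eps$ is bounded in $\dot H^1$. Since $L\to\infty$ and $\sigma\to0$, every weak limit solves $\Delta\check h=f$. The convergence is strong in $L^2(B_R)$.

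Thus the rescaled $\cA$ converges in norm, uniformly for $\lambda$ near $\lambda_0$. The $h$-block of the limit is invertible by admissibility, and gives $h_{\alpha\beta}=-2\delta V\delta_{\alpha\beta}$. The Schur complement is $q_\varpi$. Lemma \ref{lemma_fmode} and Proposition \ref{GS} give a unique simple zero $\lambda_\eps\to\lambda_0$. Its null vector can be normalized to converge to the Newtonian mode.

Extend $h$ as $-16\pi P_\theta^{-1}\cT$. Lemmas \ref{lemma_gauge} and \ref{lemma_inv} give $\Upsilon=0$, so we have a mode solution in $B_L$. If it were $\Lie_\xi(w,g)$, then $\partial_{(i}\xi_{j)}$ and $\partial_i\xi_0$ would be $O(\eps^2+\eps\|\xi\|)$ in $L^2(B_R)$. Since $m\ge2$, the Korn and Poincar\'e inequalities would give $\xi=O(\eps^2)$. This contradicts \eqref{puregauge}, as the unscaled potential has size $\eps$.

Finally, let $\Im\lambda_\eps>0$. If $P(\sigma)^{-1}1_{B_R}$ had a pole at $\eps\lambda_\eps$, its leading coefficient would produce a nonzero null solution of $P$ vanishing in $B_R$. This is impossible by unique continuation. So $h$ extends to an $H^2$ solution of the unscaled system \eqref{sys}. Unique continuation also gives $\Upsilon=0$ everywhere.
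\end{proof}

\section{High energy estimates}\label{sec_high}

In this section we fix a star as in Theorem \ref{thm_high} and let $m\to\infty$. Constants depend on the star but not on $m$.

Choose smooth axisymmetric neighborhoods $\cS\Subset\cU_1\Subset\cU$ with $k$ timelike on $\bar\cU$, and put $\cO=\cU_1\setminus\bar\cS$. On $\cU$ we use corotating Cartesian coordinates. In them the time derivative is $-i\omega$ and $(g^{ij})$ is positive definite. Lengths refer to this spatial metric, and $d$ is now the signed distance to $\partial\cS$, positive inside. Set
\[
\varkappa=|d\varphi|,\qquad z^2=\min_{\partial\cS}\mu^2\varkappa|dH|,\qquad \mathbb D=\{\omega:\ |\omega+z\sqrt m|\le z\sqrt m/2\}.
\]
We always take $\omega\in\mathbb D$ and $\sigma=m\Omega+\omega$. Thus $\Re\omega<0<\Re\sigma$.

\subsection{The Dirichlet and outgoing resolvents}

On $\cU$, the operator $P$ acts on $\check h$ as $g^{ij}\partial_i\partial_j+O(\sqrt m)\partial+O(m)$. At azimuthal number $m$ we have $m\|h\|\lesssim\|\nabla h\|$. So the Dirichlet problem on $\cU$ is coercive. Its solution $h=R^Df$ satisfies
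\begin{equation}\label{agmon}
m^2\|e^{\Phi}h\|+m\|e^\Phi\nabla h\|\lesssim\|e^\Phi f\|,\qquad\|\nabla^2h\|_{L^2(\cU_1)}\lesssim\|f\|,
\end{equation}
for every axisymmetric weight with $|\nabla\Phi|\le c'm$, where $c'$ is small.

For $\Im\sigma>0$, call a solution \emph{outgoing} if it lies in $H^2(\R^3)$. For real $\sigma$, call it outgoing if $r^{|\alpha|}\partial^\alpha(e^{-i\sigma r}h)\in L^{2,-1/2-\eta}$ near infinity for all $\alpha$ and all $\eta>0$.

\begin{prop}\label{prop_lap}
Let $m$ be large and $0\le\Im\sigma\le1$. For $f\in L^2(\cU)$ of azimuthal number $m$, the equation $P(\sigma)h=f$ has a unique outgoing solution $R^+f$ of that azimuthal number. The same holds for $\Box+\Ric$. As an operator on $L^2(\cU_1)$, the family $R^+$ is holomorphic for $\Im\sigma>0$ and norm continuous up to the real axis, and
\begin{equation}\label{close}
R^+-R^D=O(e^{-cm}).
\end{equation}
\end{prop}
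\begin{proof}
We use the non-trapping limiting absorption principle \cite{Me,VZ,Va}; see \cite[Sections 4--5]{HHV} for tensor wave operators on stationary metrics. It states that a principally scalar long range perturbation of $\Delta+\sigma^2$, with short range matrix terms, has a polynomially bounded outgoing inverse with the above continuity, provided that all relevant bicharacteristics escape. Its proof combines radial point estimates at infinity with elliptic and propagation estimates over compact sets. We check that these apply, with semiclassical parameter $1/m$.

At infinity the coefficients have the required form by Definition \ref{def_star}. Over compact sets, fields of azimuthal number $m$ are microlocally negligible off $\{\xi(\partial_\varphi)=1\}$. As $m\to\infty$, the remaining characteristic set converges to a set of null covectors with $\xi(k)=0$. It does not meet the region over $\bar\cU$, where \eqref{agmon} replaces the elliptic estimate. Elsewhere the coefficients are smooth. By hypothesis, each bicharacteristic in this set runs from the incoming to the outgoing radial set. Hence the estimates close for the operator and its adjoint, and $\|R^+\|\lesssim m^C$ on $L^2(\cU)$.

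Let $f$ be supported in $\cU_1$, and let $\chi_1\in C_c^\infty(\cU)$ be axisymmetric and equal to $1$ near $\bar\cU_1$. By \eqref{agmon}, $P\chi_1R^Df=f+O(e^{-cm}\|f\|)$. Applying $R^+$ gives \eqref{close}.
\end{proof}

\subsection{Solutions that do not radiate}

The next proof uses the wave equation for the curvature together with transport equations, as in the non-existence theorem for periodic spacetimes in \cite{AS}.

\begin{lemma}\label{lemma_rad}
Let $\sigma>0$, and let $h\in H^2_{\rm loc}$ be outgoing, with $\Upsilon=0$ and with $Ph=0$ for large $r$. Then $\Im F_r$ is constant for large $r$, and $\Im F_r\ge0$. If $\Im F_r=0$ and $Ph=0$ outside $\bar\cS$, then $h=\Lie_\xi g$ outside $\bar\cS$, with $\xi\in H^1(\cO)$ of frequency $\sigma$.
\end{lemma}
\begin{proof}
Constancy follows from Green's formula. Let $\ell=dr-dx^0$. Modulo $L^{2,1/2-\eta}$, we have $\nabla h\equiv i\sigma\ell\otimes h$, and similarly for second derivatives. The gauge condition gives $\check h\ell\equiv0$.

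Let $h_{TT}$ be the trace-free part of the restriction of $h$ to the spheres. In Minkowski space, $h$ differs from $h_{TT}$ by a symmetric product with $\ell$ and a term $O(|\check h\ell|)$. Also $\br{\check h,h}=|h_{TT}|^2+O(|\check h\ell||h|)$. Therefore
\[
\int^\infty\Bigl|32\pi\Im F_r-\sigma\int_{\partial B_r}|h_{TT}|^2dS\Bigr|\frac{dr}r<\infty .
\]
This proves $\Im F_r\ge0$. If $\Im F_r=0$, then $h_{TT}\in L^{2,-1/2}$. The symbol of the linearized curvature at $\ell$ annihilates symmetric products with $\ell$. So the linearized curvature lies in $L^{2,-1/2}$ as well.

Near infinity, choose a stationary orthonormal coframe $\vartheta^a=dx^a+O_\infty(r^{-1})$. Let $\Gamma=O_\infty(r^{-2})$ be its connection form and $\mathsf R=O_\infty(r^{-3})$ its curvature form. A vector field $\xi$ and an infinitesimal Lorentz rotation $\Xi$ change $(\delta\vartheta,\delta\Gamma)$ by $(\nabla\xi+\Xi\vartheta,\ \iota_\xi\mathsf R-\nabla\Xi)$. Evaluated on $\partial_0$, this is
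\[
\bigl(-i\sigma\xi+\Xi\vartheta(\partial_0),\ i\sigma\Xi\bigr)+O(r^{-2})(\xi,\Xi),
\]
an invertible algebraic map for large $r$. We can thus arrange $\delta\vartheta(\partial_0)=0$ and $\delta\Gamma(\partial_0)=0$, with $|\xi|+|\Xi|\lesssim|h|+|\nabla h|$.

Let $U$ be the variation of the frame components $\mathsf R_{abcd}$ in this gauge. It still lies in $L^{2,-1/2}$. Contracting the linearized structure equations with $\partial_0$ gives
\begin{align*}
-i\sigma\,\delta\vartheta-\delta\Gamma\,\vartheta(\partial_0)&=O_\infty(r^{-2})\,\delta\vartheta,\\
-i\sigma\,\delta\Gamma&=O_\infty(1)\,U+O_\infty(r^{-2})(\delta\vartheta,\delta\Gamma).
\end{align*}
Hence $(\delta\vartheta,\delta\Gamma)=O_\infty(1)\,U$.

In vacuum, $\Box\mathsf R$ is quadratic in $\mathsf R$. In the linearization of this equation, $\delta\vartheta$, $\delta\Gamma$ and their first derivatives have coefficients $O(r^{-3})$. Thus $|g^{\alpha\beta}\partial_\alpha\partial_\beta U|\lesssim r^{-2}(|U|+|\nabla U|)$. After division by $1-2M/r$, Proposition \ref{rellich} gives $U=0$. So $\delta\vartheta=0$, and $h$ is pure gauge near infinity.

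Outside $\bar\cS$, the metric is analytic in suitable stationary coordinates \cite{MzH}. So is $h$, by ellipticity. If $h=\Lie_\xi g$, then $(\xi,\nabla\xi)$ solves the Killing transport equation along curves, a linear ordinary differential equation with source $\nabla h$. It therefore continues analytically throughout the simply connected exterior, and the identity $h=\Lie_\xi g$ persists. Transport along the normals to $\partial\cS$ gives $\xi\in H^1(\cO)$.
\end{proof}

\subsection{Surface waves}

Define
\[
\fa(\psi)=\int Ng^{ij}\partial_i\psi\,\partial_j\bar\psi,\qquad\fm(\psi)=\int n'|k|^{-2}|\psi|^2,
\]
and use $\fa^{1/2}$ as the norm on $\cH$. By \eqref{hess}--\eqref{hardy},
\begin{equation}\label{cowling}
\fb_\sigma(\cdot,0;\cdot,0)=\omega^2\fm-\fa+O(m^{-1/2}),\qquad\|\cT(\psi,h)\|\lesssim\|\psi\|_\cH+\|h\|_{L^2(\cS)}.
\end{equation}

Near $\partial\cS$, let $Y=\tilde\varkappa\nabla H/|\nabla H|$, where $\tilde\varkappa\le\varkappa$ is a smooth truncation of $\varkappa$ at a large level. Then $|k|^2YH/H\ge z^2$ on $\partial\cS$. Extend $Y$ by a cutoff, keeping $|Y|\le\varkappa$. For $\psi=fe^{im\varphi}$ put
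\[
\mathsf L\psi=\bigl(\nabla f+mYf,\ m\sqrt{\varkappa^2-|Y|^2}\,f\bigr).
\]
By the reflection symmetry, $\nabla f\perp\nabla\varphi$. Integration by parts gives
\begin{equation}\label{factor}
\int Wg^{ij}\partial_i\psi\,\partial_j\bar\psi'=\int W\br{\mathsf L\psi,\mathsf L\psi'}+m\int\dv(WY)\psi\bar\psi' ,
\end{equation}
both for $W=N$, and for $W=1$ with $\psi'$ compactly supported in $\cU$. Since $\dv(NY)=n'YH/H+O(N)$, we obtain
\begin{equation}\label{lower}
(1+O(m^{-1}))\,\fa(\psi)\ge\int N|\mathsf L\psi|^2+z^2m\,\fm(\psi).
\end{equation}
Conversely, take a circle in $\partial\cS$ where the minimum $z^2$ is attained, and let $\varkappa_0$ be the value of $\varkappa$ there. For a cutoff of $e^{-m\varkappa_0d+im\varphi}$ to a small neighborhood of this circle, the limit of $\fa/(m\fm)$ is arbitrarily close to $z^2$. Thus
\begin{equation}\label{bottom}
\inf\fa/\fm=(z^2+o(1))\,m .
\end{equation}

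We now define the absorption. Let $K(\sigma)\xi=\Lie_\xi g$, for $\xi\in H^1(\cO)$ of frequency $\sigma$ and azimuthal number $m$. Time derivatives are $O(\sqrt m)$ and $m\|\xi\|\lesssim\|\nabla\xi\|$. So Korn's inequality gives
\begin{equation}\label{korn}
m\|\xi\|+\|\nabla\xi\|\lesssim\|K(\sigma)\xi\| ,
\end{equation}
and $K(\sigma)$ varies by $O(m^{-1/2})$ over $\mathbb D$. Using the positive componentwise product on $L^2(\cO)$, set
\[
\Pi(\sigma)=1-K(\sigma)\bigl(K(\bar\sigma)^*K(\sigma)\bigr)^{-1}K(\bar\sigma)^* .
\]
This family is holomorphic and uniformly bounded. For real $\sigma$ it is the orthogonal projection whose kernel consists of the pure gauge tensors. We regard $\Pi h$ as a contravariant tensor, extended by zero. It is divergence free because $K(\bar\sigma)^*\Pi=0$.

For $0\le\tau\le1$ and $\bullet\in\{D,+\}$, let $h^\bullet(\psi)$ be the solution of
\[
h=-R^\bullet\bigl(16\pi\cT(\psi,h)+i\tau\Pi h\bigr).
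\]
It exists by a Neumann series, since $R^\bullet=O(m^{-2})$ on $L^2(\cU_1)$. Put
\[
\cM^\bullet_\tau(\omega)\psi=\fb_\sigma(\psi,h^\bullet(\psi);\cdot,0).
\]
By \eqref{close} and \eqref{cowling}, these are Fredholm operators of index zero, and
\begin{equation}\label{M}
\cM^D_\tau=\omega^2\fm-\fa+O(m^{-1/2}),\qquad\cM^D_\tau-\cM^D_0=O(\tau),\qquad\cM^+_\tau-\cM^D_\tau=O(e^{-cm}).
\end{equation}
Also $h^+-h^D=O(e^{-cm})$ on $\cU_1$. With $h=h^D(\psi)$ and $Q_\sigma$ taken over $\cU$, we have
\begin{equation}\label{MD}
(\cM^D_\tau\psi,\psi)=Q_\sigma(\psi,h)+\frac{i\tau}{32\pi}(\Pi h,h).
\end{equation}

The next lemma says that the lowest surface waves have a non-trivial gravitational field outside the star.

\begin{lemma}\label{lemma_ext}
Consider a sequence $m\to\infty$ with real $\omega=-(z+o(1))\sqrt m$, with $\tau\in[0,1]$, and with $\fa(\psi)=1$ and $\|\cM^D_\tau\psi\|=O(e^{-cm})$. Then $\|\Pi h^D(\psi)\|\gtrsim m^{-(\nu+3)/2}$.
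\end{lemma}
\begin{proof}
Write $h=h^D(\psi)$ and $\fs=m^{(1-\nu)/2}$. By \eqref{M} and \eqref{lower},
\begin{equation}\label{nearmin}
z^2m\,\fm(\psi)\to1,\qquad\int N|\mathsf L\psi|^2\to0 .
\end{equation}

We first localize $\psi$. Let $\Phi=c'm\max(d,0)$ with $c'$ small, and test $\cM^D_\tau\psi$ with $e^{2\Phi}\psi$. The weight vanishes on $\cO$, so \eqref{agmon} gives $\|e^\Phi h\|\lesssim m^{-2}\|e^\Phi\psi\|_\cH$. Hence $\fa(e^\Phi\psi)\lesssim m\,\fm(e^\Phi\psi)+1$. On $d\ge A/m$ we have $mn'\lesssim m^2N/A$. For large $A$ this region is absorbed by \eqref{hardy}, and on the rest $\Phi$ is bounded. Thus $\fa(e^\Phi\psi)\lesssim1$. It follows that
\[
\|n'\omega\psi\|\lesssim\fs,\qquad\|N\nabla\psi\|\lesssim m^{-1/2}\fs,\qquad\|\nabla^jh\|_{L^2(\cU_1)}\lesssim m^{j-2}\fs\quad(j\le2).
\]
The leading part of $\cT$ is $n'H\,\delta H\,u\otimes u$. By \eqref{dH}, the function $Z=h(k,k)$ satisfies
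\begin{equation}\label{poisson}
g^{ij}\partial_i\partial_jZ=-8\pi i\mu\omega\,n'\psi+O_{L^2(\cU_1)}(m^{-1/2}\fs).
\end{equation}

Suppose that $\|\Pi h\|=o(m^{-2}\fs)$ along a subsequence. On $\cO$, write $h=\Pi h+K\xi$. Then $\|\xi\|\lesssim m^{-3}\fs$ by \eqref{korn}, and $|(K\xi)(k,k)|\lesssim\sqrt m|\xi|$. Using interpolation for the gradient, we find
\begin{equation}\label{small}
m\|Z\|_{L^2(\cO)}+\|\nabla Z\|_{L^2(\cO)}=o(m^{-1}\fs).
\end{equation}

We test \eqref{poisson} with a translate of $\psi$. Let $\Psi_t$ be the flow of $Y/|Y|^2$ near $\partial\cS$, and set $\phi=\chi_m\cdot(\psi\circ\Psi_{1/m})$. Here $\chi_m(d)$ equals $1$ for $0\le d\le d_0$ and is supported in $-c_1/m\le d\le2d_0$. Its gradient is $O(m)$ in $\cO$ and $O(1)$ in $\cS$. For small $c_1,d_0$, we have $d\circ\Psi_{1/m}\gtrsim1/m$ on its support. Hence $\|\phi\|\lesssim m^{\nu/2-1}$.

The flow is axisymmetric and $O(1/m)$-close to the identity in $C^1$, so
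\[
|\mathsf L(\psi\circ\Psi_{1/m})|^2\lesssim\bigl(|\mathsf L\psi|^2+m^{-1}|\nabla\psi|^2\bigr)\circ\Psi_{1/m}.
\]
By \eqref{nearmin}, $\mathsf L\phi$ is $o(m^{\nu/2})$ in $L^2$, apart from a term of size $O(m^{\nu/2})$ supported in $\cO$. Now \eqref{factor} with $W=1$, together with \eqref{poisson} and \eqref{small}, gives
\begin{equation}\label{orth}
\omega\int n'\psi\bar\phi=o(m^{\nu/2-1}\fs)=o(m^{-1/2}).
\end{equation}

On the other hand, $|(\partial_t+m)(\psi\circ\Psi_t)|\lesssim|\mathsf L\psi|\circ\Psi_t$ and $d^{\nu-1}\le(d+t)^\nu/t$. Therefore
\[
\|\phi-e^{-1}\psi\|_{L^2(n')}\lesssim\Bigl(\int N|\mathsf L\psi|^2\Bigr)^{1/2}\int_0^{1/m}t^{-1/2}\,dt+m^{-1}=o(m^{-1/2}).
\]
By \eqref{nearmin}, $|\int n'\psi\bar\phi|\gtrsim1/m$. This contradicts \eqref{orth}.
\end{proof}

\subsection{Construction of the growing modes}

\begin{proof}[Proof of Theorem \ref{thm_high}]
We begin with the family $\omega^{-2}\cM^D_0=\fm-\omega^{-2}\fa+O(m^{-3/2})$. By \eqref{MD}, it is Hermitian for real $\omega$. By Cauchy's estimates, its derivative in the inner half of $\mathbb D$ is $2\omega^{-3}\fa+O(m^{-2})$. This is negative definite on the real axis, so the eigenvalues are strictly monotone. By \eqref{bottom}, there is a zero $\omega_m=-(z+o(1))\sqrt m$. The same derivative bound shows that the zeros within distance $2$ of $\omega_m$ are real, and that
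\begin{equation}\label{resbound}
\|\cM^D_0(\omega)^{-1}\|\lesssim\sqrt m/\operatorname{dist}(\omega,\text{zeros}),\qquad|\omega-\omega_m|\le1 .
\end{equation}

The number of these zeros is at most the number of eigenvalues of $\fm$, relative to $\fa$, above a fixed multiple of $1/m$. This is polynomially bounded in $m$. To see it, use \eqref{hardy} with $\eta$ a small multiple of $1/m$, and Weyl's bound for the embedding $H^1\subset L^2$ on $\{d>\eta\}$. Hence there is a disc $B$ around $\omega_m$, of radius at most $1$, with $\|(\cM^D_0)^{-1}\|\le m^{C}$ on $\partial B$.

Put $\tau_0=m^{-C-1}$. By \eqref{M}, all families used below are invertible on the part of $\partial B$ where they are defined. By Proposition \ref{GS}, $\cM^D_{\tau_0}$ has a zero in $B$.

\emph{Step 1. There are no zeros of $\cM^D_{\tau_0}$ in $B$ with $\Im\omega<0$.} Let $\psi$ be a unit null vector, so that $\omega^2\fm(\psi)=1+o(1)$. For the fixed profiles $\psi$ and $h=h^D(\psi)$, we have $Q_\sigma=\omega^2\fm(\psi)-1+O(m^{-1/2})$ on $\mathbb D$. The imaginary part of \eqref{MD} gives
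\[
0=\frac{2+o(1)}{\Re\omega}\,\Im\omega+\frac{\tau_0}{32\pi}\|\Pi(\Re\sigma)h\|^2 .
\]
Since $\Re\omega<0$, this forces $\Im\omega\ge0$.

\emph{Step 2. No convex combination of $\cM^D_{\tau_0}$ and $\cM^+_{\tau_0}$ has a real zero in $B$.} A unit null vector would satisfy $\|\cM^D_{\tau_0}\psi\|=O(e^{-cm})$. By \eqref{MD}, $\tau_0\|\Pi h^D\|^2=O(e^{-cm})$. For large $m$ this contradicts Lemma \ref{lemma_ext}.

\emph{Step 3. For $0\le\tau\le\tau_0$, the family $\cM^+_\tau$ has no real zero in $B$.} A unit null vector gives an outgoing solution of \eqref{sys} with $f=-i\tau\Pi h^+$. Lemma \ref{lemma_gauge} and Proposition \ref{prop_lap} show that $\Upsilon=0$. The imaginary part of \eqref{flux} is
\[
\Im F_r+\frac\tau{32\pi}\|\Pi h^+\|^2=0 .
\]
Since $\sigma>0$, both terms vanish by Lemma \ref{lemma_rad}. In particular $f=0$. The same lemma then gives $\Pi h^+=0$. So $\Pi h^D=O(e^{-cm})$, again contradicting Lemma \ref{lemma_ext}.

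By Steps 1 and 2, $\cM^D_{\tau_0}$ has a zero in the open upper half of $B$. We apply Proposition \ref{GS} on this half-disc, first to the homotopy of Step 2 and then to that of Step 3. It follows that $\cM^+_0$ has a zero with $\Im\omega>0$. By \eqref{M} and \eqref{resbound}, $\Im\omega$ is exponentially small.

Lemma \ref{lemma_gauge} and Proposition \ref{prop_lap} show that a unit null vector gives a mode solution with $h\in H^2$. If it were pure gauge, then \eqref{korn} on $\cS$ and \eqref{puregauge} would give $\|\psi\|_{L^2}\lesssim m^{-3}$. This is impossible since $\fm(\psi)\asymp1/m$.
\end{proof}

\section{Low energy estimates}\label{sec_low}

We return to the resonant states of Theorem \ref{thm_qnm}, rescaled as in its proof. Now $m$ is fixed, $L=\delta/\eps$ and $\sigma=\eps\lambda_\eps$. The imaginary part of $\lambda_\eps$ is far smaller than the errors in Section \ref{sec_qnm}. We will read it off from the flux in the region $r\sim1/\eps$. Put
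\[
e=\tfrac12(1,i,0),\qquad\bar\partial=e\cdot\nabla,\qquad G(y)=e^{i\lambda_0|y|}/|y|.
\]
The main result of this section identifies the field in that region.

\begin{prop}\label{prop_wave}
On $0<|y|<\delta$, the tensor $\eps^{-m-1}\check h(y/\eps)$ converges locally smoothly to the tensor $U$ given by
\[
U^{00}=b\,\bar\partial^mG,\qquad U^{0j}=i\lambda_0b\,e^j\bar\partial^{m-1}G,\qquad U^{ij}=-\lambda_0^2b\,e^ie^j\bar\partial^{m-2}G,
\]
where $b=4(-1)^mI/m!$.
\end{prop}

\subsection{Uniform weighted estimates}

We use the weight $\varrho=\min(\br r,L)$. It is a power weight in the zero energy region and is constant where complex scaling takes place.

\begin{lemma}\label{lemma_weight}
Let $l\ge0$ be an integer, and let $u\in H^1$ be a function whose azimuthal number is at least $l$ in absolute value. If $|t(u,v)|\le\|\varrho^{\mp l}Dv\|$ for all $v\in H^1$, then $\|\varrho^{\pm l}Du\|\lesssim1$, uniformly in $\eps$.
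\end{lemma}
\begin{proof}
Consider first the lower signs. Lemma \ref{lemma_inv} gives $\|Du\|\lesssim L^l$. Take $v=\varrho^{-2l}\bar u$ and put $\tilde u=\varrho^{-l}u$. The region $r\ge L$ contributes $O(1)$, so
\[
\Re t(u,v)\ge\|\nabla\tilde u\|^2-l^2\|\tilde u/r\|^2-|\sigma|^2\|\tilde u\|^2-O(1).
\]
Only spherical harmonics of degree at least $l$ occur. Hardy's inequality thus reads $(l+\frac12)\|\tilde u/r\|\le\|\nabla\tilde u\|$. Splitting at $r=\eta/|\sigma|$ gives $|\sigma|^2\|\tilde u\|^2\le\eta^2\|\tilde u/r\|^2+O_\eta(1)$. Hence $\|D\tilde u\|^2\lesssim\|D\tilde u\|+1$. The upper signs follow by duality, since $t$ is symmetric.
\end{proof}

Let $u_0=\check h^{00}$, $u_1=(\check h^{0i})$ and $u_2=(\check h^{ij})$. In the basis $e,\bar e,e_3$, the components of $u_j$ have azimuthal numbers at least $m-j$. Equality holds only for the coefficient of $e^{\otimes j}$. The equation for $h$ is
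\begin{equation}\label{weak}
t(u,v)=16\pi\int\cT\cdot v\,dx+\mathfrak e(u,v).
\end{equation}
Put $N_j=\eps^{-j}\|\varrho^{m-j}Du_j\|$. Using $\varrho\lesssim\eps^{-1}$, Lemma \ref{lemma_weight}, \eqref{err} and \eqref{sizes}, we obtain
\[
N_j\lesssim1+\sum_{i=0}^2\eps^{2-(j-i)_+}N_i .
\]
The only coefficient that is not small is that of $N_0$ in the bound for $N_2$. It represents the gravitational stresses. The system is triangular up to small terms, so
\begin{equation}\label{N}
\|\varrho^{m-j}Du_j\|\lesssim\eps^j,\qquad j=0,1,2 .
\end{equation}

\subsection{The limit in the wave zone}

\begin{proof}[Proof of Proposition \ref{prop_wave}]
Let $u_*$ be a component of $u_j$, of azimuthal number $l\ge m-j$. Let $f\in C_c^\infty(B_\delta)$ have azimuthal number $-l$. In the variable $y=\eps x$, the complex scaling is independent of $\eps$. Solve
\[
-J_\theta(\Delta_y^\theta+\lambda_\eps^2)\phi=f .
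\]
Then $\phi$ converges in every Sobolev space. By the argument of Lemma \ref{lemma_inv}, its limit equals $G*f/4\pi$ in $B_\delta$. It vanishes to order $l$ at the origin, with leading term $\bar\zeta^{\,l}\bar\partial^l\phi(0)/l!$. With $\phi_\eps(x)=\phi(\eps x)$, equation \eqref{weak} gives
\begin{equation}\label{test}
\int\eps^{-m-1}u_*(y/\eps)f(y)\,dy=\eps^{-m}\Bigl(16\pi\int\cT_*\phi_\eps\,dx+\mathfrak e(u,\phi_\eps)\Bigr).
\end{equation}

We bound the right side for any $\phi$ vanishing to order $l'\ge m-j$. By \eqref{sizes}, the first term is $O(\eps^{l'+j-m})$. For $r\le L$ we have $|D\phi_\eps|\lesssim\eps^{l'}\br r^{l'-1}$, and $\|D\phi_\eps\|\lesssim\eps^{-1/2}$ globally. Thus
\[
\|\br r^{-3/4}\varrho^{i-m}D\phi_\eps\|\lesssim\begin{cases}\eps^{l'},&l'\le m-i,\\ \eps^{m-i+1/4},&l'>m-i.\end{cases}
\]
By \eqref{err} and \eqref{N}, the contribution of $u_i$ to the second term is $O(\eps^{2+i+l'-m})$ in the first case and $O(\eps^{9/4})$ in the second. So the right side of \eqref{test} is $O(1)$ for $l'=m-j$ and $O(\eps)$ for $l'>m-j$.

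Consequently, the components with $l>m-j$ tend to zero. For $l=m-j$, any subsequential limit of the right side is a multiple of $\bar\partial^l\phi(0)$. For $j=0$ the term $\mathfrak e$ does not contribute, and the multiple is $16\pi I/m!$. Every subsequential limit in distributions therefore has the form
\[
U^{00}=b\,\bar\partial^mG,\qquad U^{0j}=b_1e^j\bar\partial^{m-1}G,\qquad U^{ij}=b_2e^ie^j\bar\partial^{m-2}G .
\]
Away from $y=0$, the rescaled equations converge smoothly to the Helmholtz equation. The convergence is thus smooth there. The gauge condition passes to the limit as $-i\lambda_0U^{0\alpha}+\partial_jU^{j\alpha}=0$. It gives $b_1=i\lambda_0b$ and $b_2=i\lambda_0b_1$. In particular, the limit is unique.
\end{proof}

Note that the gravitational stresses do contribute to $b_2$. The gauge condition makes it unnecessary to compute them.

\subsection{The multipole formula}

\begin{proof}[Proof of Theorem \ref{thm_low}]
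We take the imaginary part of \eqref{flux}, with $f=0$ and $r=L/2$, and divide by $\eps^4$.

By \eqref{N}, $\eps\|h\|_{L^2(B_r)}\to0$. Hence the gravitational part of $\eps^{-4}\partial_\lambda Q$ tends to zero. By \eqref{limb}, the fluid part tends to $\partial_\varpi q_{\varpi_0}(\psi)=2E/\varpi_0$. Both limits are uniform on the segment from $\Re\lambda_\eps$ to $\lambda_\eps$. Since $Q$ is real on the real axis,
\begin{equation}\label{imQ}
\eps^{-4}\Im Q=\bigl(2E/\varpi_0+o(1)\bigr)\Im\lambda_\eps .
\end{equation}

By Proposition \ref{prop_wave},
\[
\eps^{-4}\Im F_r=\frac{\eps^{2m+1}}{32\pi}\Bigl(\Im\int_{|y|=\delta/2}\br{\partial_{|y|}U,\check U}\,dS+o(1)\Bigr).
\]
As $\lambda_0$ is real, the imaginary part of this integral is independent of the radius. We evaluate it at infinity. With $\hat y=y/|y|$ and $X=(e\cdot\hat y,e)$, the leading term of $U$ is
\[
b(i\lambda_0)^m(e\cdot\hat y)^{m-2}\,X\otimes X\,G .
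\]
Write $|e\cdot\hat y|=\varsigma/2$, where $\varsigma$ is the sine of the polar angle. Then $\br{X,X}=\frac12-\frac14\varsigma^2$ and $|X^\alpha X_\alpha|=\frac14\varsigma^2$. The imaginary part of the integral thus equals
\[
|b|^2\lambda_0^{2m+1}\,\frac{4^{2-m}}{32}\int_{\mathbb S^2}\varsigma^{2m-4}\bigl(8-8\varsigma^2+\varsigma^4\bigr)\,dS .
\]
We have $\int_{\mathbb S^2}\varsigma^{2j}dS=4\pi\,4^j(j!)^2/(2j+1)!$. So the last integral is $\frac{(m+1)(m+2)}{m(m-1)}\int_{\mathbb S^2}\varsigma^{2m}dS$. Inserting $|b|=4|I|/m!$ gives
\[
\eps^{-4}\Im F_r=\eps^{2m+1}\Bigl(\frac{(m+1)(m+2)}{m(m-1)(2m+1)!}\,\lambda_0^{2m+1}|I|^2+o(1)\Bigr).
\]
The sum of this expression and \eqref{imQ} vanishes. Since $I\neq0$ by Lemma \ref{lemma_fmode}, this proves \eqref{formula}.
\end{proof}

\begin{thebibliography}{ERGH76}

\bibitem[AS18]{AS} S. Alexakis and V. Schlue, \emph{Non-existence of time-periodic vacuum space-times}, J. Differential Geom. 108 (2018).

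\bibitem[BKRR06]{BKRR} S. Bauer, M. Kunze, G. Rein and A. D. Rendall, \emph{Multipole radiation in a collisionless gas coupled to electromagnetism or scalar gravitation}, Comm. Math. Phys. 266 (2006).

\bibitem[Bla14]{Bl} L. Blanchet, \emph{Gravitational radiation from post-Newtonian sources and inspiralling compact binaries}, Living Rev. Relativ. 17 (2014).

\bibitem[Bur71]{Bu} W. L. Burke, \emph{Gravitational radiation damping of slowly moving systems calculated using matched asymptotic expansions}, J. Math. Phys. 12 (1971).

\bibitem[Cha70]{Ch} S. Chandrasekhar, \emph{Solutions of two problems in the theory of gravitational radiation}, Phys. Rev. Lett. 24 (1970).

\bibitem[DZ19]{DZ} S. Dyatlov and M. Zworski, \emph{Mathematical theory of scattering resonances}, AMS, 2019.

\bibitem[ERGH76]{ERGH} J. Ehlers, A. Rosenblum, J. N. Goldberg and P. Havas, \emph{Comments on gravitational radiation damping and energy loss in binary systems}, Astrophys. J. 208 (1976).

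\bibitem[Fri78]{Fr} J. L. Friedman, \emph{Generic instability of rotating relativistic stars}, Comm. Math. Phys. 62 (1978).

\bibitem[FS78]{FS} J. L. Friedman and B. F. Schutz, \emph{Secular instability of rotating Newtonian stars}, Astrophys. J. 222 (1978).

\bibitem[GH08]{GH} C. Guillarmou and A. Hassell, \emph{Resolvent at low energy and Riesz transform for Schr\"odinger operators on asymptotically conic manifolds. I}, Math. Ann. 341 (2008).

\bibitem[HHV21]{HHV} D. H\"afner, P. Hintz and A. Vasy, \emph{Linear stability of slowly rotating Kerr black holes}, Invent. Math. 223 (2021).

\bibitem[Hei95]{He} U. Heilig, \emph{On the existence of rotating stars in general relativity}, Comm. Math. Phys. 166 (1995).

\bibitem[HS86]{HS} B. Helffer and J. Sj\"ostrand, \emph{R\'esonances en limite semi-classique}, M\'em. Soc. Math. France 24--25 (1986).

\bibitem[H\"or85]{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators III, IV}, Springer, 1985.

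\bibitem[Hun86]{Hu} W. Hunziker, \emph{Distortion analyticity and molecular resonance curves}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 45 (1986).

\b
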